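\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aff}{Aff}

\title{The Berezinskii-Kosterlitz-Thouless phase of dilute Bose gases:\\ hard discs and films of hard spheres}
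\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bosonic hard discs in the plane, and bosonic hard spheres in a film of fixed thickness, at fixed small density and positive temperature. We prove that at low temperature the locally averaged one-particle density matrix of the Gibbs state is bounded above and below by negative powers of the distance, uniformly in the volume. The exponent in the lower bound can be taken arbitrarily small in the dilute limit. This establishes the quasi-long-range order predicted by Berezinskii, Kosterlitz and Thouless.
\end{abstract}

\section{Introduction}

The theory of dilute Bose gases rests on the idea that, at low temperature, the particles share a common phase over long distances. In three dimensions this picture leads to the Lee-Huang-Yang formula for the ground state energy. For hard spheres the formula is now a theorem: the lower bound is due to Fournais-Solovej \cite{FS} and the upper bound to Basti-Brooks-Cenatiempo-Olgiati-Schlein \cite{BBCOS}. Energy asymptotics, however, test the phase only over distances not much larger than the healing length. Coherence at all distances, that is, Bose-Einstein condensation in the thermodynamic limit, has been obtained for hard spheres in the recent preprints \cite{OA1,OA2}.

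In a planar geometry the question is more delicate, because there is no condensation at any positive temperature \cite{Ho}. Berezinskii \cite{Be} and Kosterlitz-Thouless \cite{KT} predicted that a phase transition nevertheless takes place. At high temperature the one-particle density matrix $\gamma$ decays exponentially, while at low temperature
\begin{equation}\label{eq:BKT}
\gamma(x,y)\sim |x-y|^{-\eta}
\end{equation}
with a small exponent $\eta>0$. The transition has been observed in helium films \cite{BR} and in dilute atomic gases \cite{HKCBD}. For the dilute limit, see \cite{FH}.

For classical rotators, a power law lower bound was proven by Fr\"ohlich-Spencer \cite{FrS}. New proofs were given in \cite{EL,AHPS}, and diluted lattices were treated in \cite{DG}. These works rely on an explicit duality or on correlation inequalities, which are not available for particles with a hard core. For the dilute two-dimensional Bose gas, the ground state energy is known to second order \cite{LY,FGJMO}, the free energy has been studied in \cite{DMS,MS,HJ}, and exponential decay of $\gamma$ above the expected critical temperature was shown in \cite{SU}. We are not aware of a result that excludes exponential decay for hard discs at any positive temperature. In this paper we prove two-sided bounds of the form \eqref{eq:BKT}.

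Let $\bT_L$ be the circle of length $L$. We work at temperature $T=1/\beta$ and chemical potential $\mu>0$, and we call $\xi=\mu^{-1/2}$ the healing length. The particles move in
\[
\Lambda=\bT_L^2 \quad (d=2,\text{ hard discs}) \qquad\text{or}\qquad \Lambda=\bT_L^2\times\bT_{h\xi}\quad (d=3,\text{ film of hard spheres}).
\]
Let $\Gamma$ be the collection of finite sets $X\subset\Lambda$ whose points have mutual distances larger than $\fa$. We equip $\Gamma$ with the measure $dX$ that equals $dx_1\dots dx_n/n!$ on sets with $n$ points, so that $L^2(\Gamma)$ is the bosonic Fock space with hard cores. Let $H$ be the operator $\sum_j-\Delta_{x_j}$ with Dirichlet conditions at $|x_i-x_j|=\fa$, and let $\cN$ be the number of particles. We set
\[
\cK=H-\mu\cN,\qquad Z=\tr e^{-\beta\cK},\qquad \gamma(x,y)=Z^{-1}\tr\, a_x^*a_y\,e^{-\beta\cK},
\]
where $(a_x\psi)(X)=\psi(X\cup x)$. The kernel $\gamma$ is non-negative, and $\rho=\gamma(x,x)$ is the density. For $x,y\in\bT_L^2$, let $\bar\gamma(x,y)$ be the average of $\gamma(x',y')$ over all $x',y'\in\Lambda$ whose planar coordinates are within distance $200\,\xi$ of $x$ and of $y$, respectively. Finally, let $\rho_0=\mu|\log\mu\fa^2|$ if $d=2$ and $\rho_0=\mu/\fa$ if $d=3$.

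\begin{theorem}\label{thm:main}
Fix $\theta,\eta>0$ and, if $d=3$, fix $h>0$. There are constants $c,C>0$ with the following property. If $\mu\fa^2\le c$, $0<T\le\theta\mu$ and $L\geq C\xi$, then $c\rho_0\le\rho\le C\rho_0$ and
\begin{equation}\label{eq:main}
c\,\rho\,\Big(1+\frac{|x-y|}{\xi}\Big)^{-\eta}\;\le\;\bar\gamma(x,y)\;\le\;\frac{C}{\fa^{d}}\Big(1+\frac{|x-y|}{\xi}\Big)^{-cT/(\rho\,\xi^{d-2})}
\end{equation}
for all $x,y\in\bT_L^2$ with $|x-y|\le L/20$.
\end{theorem}

\textbf{Remark.} The main statement is the lower bound; the upper bound follows the method of McBryan-Spencer \cite{MBS} and Koma-Tasaki \cite{KoT}. The constants do not depend on $L$, so \eqref{eq:main} persists in the thermodynamic limit. In particular, the zero momentum mode contains at least a constant times $L^{2-\eta}$ particles. For $\mu<0$, in contrast, $\gamma$ is dominated by the kernel of the ideal gas and decays exponentially \cite{Gi}. Hence the gas changes phase as $\mu$ increases at any fixed, small value of $T\fa^2$.

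\medskip

\textbf{Remark.} We identify neither the critical temperature nor the exact exponent. For $d=2$, the theorem covers temperatures up to any fixed multiple of $\mu\asymp\rho/|\log\rho\fa^2|$, whereas the transition is expected near $4\pi\rho/\log|\log\rho\fa^2|$. The expected exponent in our regime is $T/(4\pi\rho)$. Only the upper bound in \eqref{eq:main} has an exponent of this order.

\medskip

Let us describe the proof of the lower bound. Since $e^{-\beta\cK/2}$ has a non-negative kernel, $\gamma(x,y)$ is an overlap of two measures; this point of view goes back to Penrose-Onsager \cite{PO}. The overlap is large if, after a particle has been removed from a typical configuration, it is hard to tell whether it was taken near $x$ or near $y$. We divide $\Lambda$ into cells with size of order $\xi$, and we reveal so much of the Feynman-Kac representation that what remains is a family of independent fair coins. Each coin decides in which of two neighbouring cells a certain particle is found. This reduction is exact. Its price is that a sparse set of edges of the cell lattice carries no coins.

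It remains to see that the coins hide the transfer of a particle from one cell to a distant one. By a Fourier transform, this holds if the difference of two distant phases can be \emph{estimated} from noisy observations of the differences between neighbouring phases. This is the synchronization problem of Abbe-Massouli\'e-Montanari-Sly-Srivastava \cite{AMMSS}, used by Garban-Spencer \cite{GSp} in three dimensions; for a related reconstruction problem in the plane, see \cite{GSe}. We solve it with a polynomial loss by removing vortices scale by scale, in the spirit of \cite{FrS} and of the decoders of G\'acs \cite{Ga} and Bravyi-Haah \cite{BH}. Since the noise is independent, no ratio of partition functions has to be controlled at this stage.

In Section \ref{sec:res} we construct the coins and state two propositions. Theorem \ref{thm:main} is deduced from them in Section \ref{sec:proof}. Section \ref{sec:apri} contains bounds on the Gibbs state, which imply that edges without coins are rare. The estimator for the phase is constructed in Section \ref{sec:phase}. We do not use the results of \cite{OA1,OA2}.

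\section{The Resampling}\label{sec:res}

We choose the unit of length between $40\,\xi$ and $50\,\xi$, in such a way that $L$ is an integer. Then
\[
1600\le\mu\le2500,\qquad \beta\geq\beta_0:=\min\{1,(2500\,\theta)^{-1}\},
\]
and $\fa$ is small. We set $g=1/|\log\fa|$ if $d=2$ and $g=\fa$ if $d=3$, so that $\rho_0\asymp1/g$. Unless indicated otherwise, constants $c,C$ depend only on $\theta$ and $h$.

A \emph{cell} is a unit square of $\bT_L^2$, multiplied by the transverse circle if $d=3$. The cells are the vertices of a discrete two-dimensional torus, whose edges we orient east and north. We write $u(e)$ for the initial cell of an edge $e$, and we identify $e$ with the union of its two cells.

By the Feynman-Kac formula \cite{Gi}, $Z$ is the total mass of a measure on finite families of Brownian trajectories, with generator $\Delta$, on the time interval $[-\beta/2,\beta/2]$. The initial and the final configurations coincide as sets, every trajectory has weight $e^{\beta\mu}$, and no two trajectories \emph{collide}, meaning that they never come within distance $\fa$ at the same time. We denote the normalized measure by $\bP$. If $k(X,X')$ is the kernel of $e^{-\beta\cK/2}$, the configurations at the times $0$ and $\beta/2$ have the joint density $\mathsf P=k^2/Z$. Therefore
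\begin{equation}\label{eq:overlap}
\gamma(x,y)=\int dX\,dX'\,\sqrt{\mathsf P(X\cup x,X')\,\mathsf P(X\cup y,X')}\,.
\end{equation}
We write $\Aff(\nu_1,\nu_2)=\int\sqrt{d\nu_1d\nu_2}$ for the Hellinger affinity of two finite measures. It is increasing in each argument and jointly concave.

Fix $0<\tau\le\beta_0/4$. From now on, a \emph{path} $\omega$ is the restriction of a trajectory to the window $[-\tau,\tau]$, and $\omega^\pm=\omega(\pm\tau)$. The \emph{exterior data} are the restrictions of the trajectories to $|t|\geq\tau$; they include the pairs $(\omega^-,\omega^+)$. Given these data, the paths are independent Brownian bridges, with laws $\sB_{\omega^-,\omega^+}$, conditioned not to collide.

We call $(x,y)$ \emph{admissible} for the edge $e$ if $x\in u(e)$ and $|x-y|\le1$. In this case, for $z\in e$, consider the curve that runs at constant speed along shortest segments from $x$ at time $-\tau$ to $z$ at time $0$, and on to $y$ at time $\tau$. On each half of the window, add to it an independent Brownian bridge from $0$ to $0$, conditioned to stay in the unit ball. We call the result a \emph{detour} for $e$ through $z$. It stays within distance $2$ of $e$. Let $\sQ^e_{x,y}$ be its law when $z$ is uniform in $e$. The density of $\sQ^e_{x,y}$ with respect to $\sB_{x,y}$ is bounded by a constant depending on $\tau$. Hence there is $\kappa=\kappa(\tau)>0$ such that
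\begin{equation}\label{eq:pi}
\pi_e(\omega):=\kappa\,\frac{d\sQ^e_{\omega^-,\omega^+}}{d\sB_{\omega^-,\omega^+}}(\omega)\le\frac12\,.
\end{equation}
We set $\pi_e(\omega)=0$ if the endpoints of $\omega$ are not admissible for $e$. Endpoints are admissible for at most two edges.

Let $m\in\mathbb N$ and $\eps>0$, and put $M=4m$ and $n_*=\eps\kappa/g$. We take $\fa$ so small that $n_*\geq2m$. We enlarge the probability space in four steps.
\begin{enumerate}
\item Independently of the others, each path $\omega$ receives the \emph{mark} $e$ with probability $\pi_e(\omega)$, and no mark with the remaining probability.
\item An edge $e$ is \emph{active} if at least $n_*$ paths have the mark $e$. In this case we choose uniformly an ordered list of $m$ of them, the \emph{mobile} paths of $e$.
\item Every cell has $M$ numbered \emph{slots}. The mobile paths with $\omega(0)$ in the cell are assigned to distinct slots, uniformly at random. The position of an occupied slot is the point $\omega(0)$. Empty slots get independent uniform positions in the cell.
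\item To every mobile path of $e$ and every slot in the two cells of $e$, we attach a detour through that slot, with the endpoints of the path. For the slot occupied by the path, this is the path itself. All other detours are sampled independently.
\end{enumerate}
An active edge is \emph{open} if no detour of its mobile paths collides with a non-mobile path, or with a detour of another mobile path through a different slot. All remaining edges are \emph{closed}, and $\cC$ denotes the set of closed edges.

Let $w_m(j)=2^{-m}\binom mj$. Given $\cC$, let $\zeta_e\in[-1/2,1/2]$ be independent random variables. They are uniform on closed edges, and on open edges they have the even density
\begin{equation}\label{eq:noise}
\Big|\sum_{j=0}^m\sqrt{w_m(j)}\,e^{2\pi ij\zeta}\Big|^2 .
\end{equation}
We write $\bE_\zeta$ for the expectation over these variables, at fixed $\cC$. A measurable function $U$ of the variables $\zeta_e$ modulo $1$ is a \emph{phase estimator} for the cells $u,v$ if $|U|=1$ and
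\begin{equation}\label{eq:cov}
U(\zeta+\nabla\vartheta)=e^{2\pi i(\vartheta_v-\vartheta_u)}\,U(\zeta)
\end{equation}
almost everywhere, for every real function $\vartheta$ on the cells. The next lemma is the link between the Bose gas and the lattice problem.

\begin{lemma}\label{lm:red}
Let $U$ be a phase estimator for two cells $u\neq v$, and let $O$ be the event that all edges incident to $u$ or to $v$ are open. Then
\[
\int_udx\int_vdy\;\gamma(x,y)\geq\frac{c\,n_*}{m^3}\;\bE\Big[\one_O\,\big|\bE_\zeta U\big|\Big].
\]
\end{lemma}

\begin{proof}
Let $\cD_0$ consist of the exterior data, the marks, the lists of mobile paths (identified by their endpoints), the non-mobile paths, the positions of the slots and all detours. The only information missing from $\cD_0$ is the assignment of the mobile paths to the slots. The set $\cC$ is determined by $\cD_0$.

Fix the exterior data and ignore for a moment the exclusion of collisions. By \eqref{eq:pi}, a path with the mark $e$ has the law $\sQ^e_{\omega^-,\omega^+}$. So each mobile path chooses one of its two cells by a fair coin, and the assignment inside each cell is a uniform injection. Whatever the assignment is, the positions of the slots are independent and uniform, and given these positions all detours are independent, with the laws described above. Thus the assignment is independent of $\cD_0$.

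Now restore the exclusion of collisions, and let $\cD$ consist of $\cD_0$ and of the slots assigned to the mobile paths of closed edges. By the definition of open edges, the absence of collisions is determined by $\cD$. Hence, given $\cD$, the mobile paths of open edges still choose their cells by independent fair coins, and they occupy a uniformly random subset of the remaining slots in each cell. Let $P(\mathbf n)$ be the conditional probability that their numbers in the cells are $\mathbf n=(n_w)$.

Let $x,y$ be the positions of the first slots of $u$ and $v$, and let $X_t$ be the configuration at time $t$. Let $\nu_1$ be the law of $(X_0\setminus x,X_{\beta/2},x,y)$, restricted to the event that the slot at $x$ is occupied and the slot at $y$ is empty. Let $\nu_2$ be the law of $(X_0\setminus y,X_{\beta/2},x,y)$, restricted to the event that the slot at $y$ is occupied and the slot at $x$ is empty. Given all paths and marks, a specified path is mobile with probability at most $m/n_*$, and the position of an empty slot is uniform. Hence
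\[
\nu_1\le\frac{Cm}{n_*}\,\mathsf P(X\cup x,X')\,dX\,dX'\,dx\,dy,
\]
and the same holds for $\nu_2$ with $X\cup y$ in place of $X\cup x$. By \eqref{eq:overlap} and concavity,
\[
\int_u\int_v\gamma\geq\frac{cn_*}{m}\Aff(\nu_1,\nu_2)\geq\frac{cn_*}{m}\,\bE\Aff(\nu_1^{\cD},\nu_2^{\cD}),
\]
where $\nu_i^{\cD}$ are the corresponding conditional measures. Let $\mathbf n$ count the slots occupied by mobile paths of open edges, leaving out the two distinguished slots. Given $\mathbf n$, these slots have the same law under both measures. On $O$ we therefore find
\begin{align*}
\Aff(\nu_1^{\cD},\nu_2^{\cD})&=\sum_{\mathbf n}\sqrt{P(\mathbf n+\delta_u)P(\mathbf n+\delta_v)}\prod_{w=u,v}\frac{\sqrt{(n_w+1)(M-n_w)}}{M}\\
&\geq M^{-2}\sum_{\mathbf n}\sqrt{P(\mathbf n+\delta_u)P(\mathbf n+\delta_v)}\,,
\end{align*}
because $0\le n_u,n_v\le M-1$ in all non-vanishing terms.

To bound the last sum, let $j_e$ be the number of mobile paths of an open edge $e$ that choose its final cell, and let $j_e=0$ on closed edges. Then $\langle j,\nabla\vartheta\rangle=\langle\mathbf n(j)-\mathbf n(0),\vartheta\rangle$. Consider
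\[
\phi(\zeta)=\sum_j e^{2\pi i\langle j,\zeta\rangle}\prod_{e\text{ open}}\sqrt{w_m(j_e)}=\sum_{\mathbf n}\phi_{\mathbf n}(\zeta),
\]
where $\phi_{\mathbf n}$ collects the terms with $\mathbf n(j)=\mathbf n$. The joint density of $\zeta$ is $|\phi|^2$, and $\|\phi_{\mathbf n}\|_2^2=P(\mathbf n)$. Under $\zeta\to\zeta+\nabla\vartheta$, the function $\phi_{\mathbf n}$ is multiplied by $e^{2\pi i\langle\mathbf n-\mathbf n(0),\vartheta\rangle}$. From \eqref{eq:cov} we conclude that
\[
|\bE_\zeta U|=\Big|\sum_{\mathbf n}\langle\phi_{\mathbf n+\delta_v},U\phi_{\mathbf n+\delta_u}\rangle\Big|\le\sum_{\mathbf n}\sqrt{P(\mathbf n+\delta_u)P(\mathbf n+\delta_v)}\,. \qedhere
\]
\end{proof}

To use Lemma \ref{lm:red}, we need to know that closed edges are rare and that good phase estimators exist. This is the content of the following two propositions.

\begin{proposition}\label{prop:closed}
For all $m\in\mathbb N$ and $p>0$ we can choose $\eps,\tau>0$ such that, for all sufficiently small $\fa$, uniformly in $\beta\geq\beta_0$ and $L\geq C$,
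\begin{equation}\label{eq:peierls}
\bP(A\subset\cC)\le p^{|A|}\qquad\text{for every finite set of edges }A.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:phase}
For every $\eta>0$, the following holds if $p>0$ is small enough. Let $\cC$ be a random set of edges of $\bZ^2$ satisfying \eqref{eq:peierls}. Given $\cC$, let $\zeta_e\in[-1/2,1/2]$ be independent, uniform for $e\in\cC$, and distributed with a fixed even density with second moment at most $p$ for $e\notin\cC$. Then for all $u\neq v$ there is a phase estimator $U$, depending only on edges within distance $4|u-v|+C$ of $u$, such that
\[
|\bE_\zeta U|\geq(2+|u-v|)^{-\eta}
\]
with probability at least $3/4$.
\end{proposition}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Besides the two propositions, we use here Lemmas \ref{lm:F}--\ref{lm:ruelle} from the next section. For a function $w$ on $\Lambda$, we write $\cN(w)=\sum_{x\in X}w(x)$.

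Lemma \ref{lm:ruelle}(a), applied to a single cell, gives $\rho\geq c/g$. The Peierls-Bogoliubov inequality and Lemma \ref{lm:F}(a) give $\bE\,\cN(\one_u)\le F(\one_u)\le C/g$. This proves the bounds on $\rho$.

Given $\eta$, we fix $p\le1/32$ as in Proposition \ref{prop:phase}. Under the density \eqref{eq:noise}, the mean of $\cos2\pi\zeta$ is $\sum_j\sqrt{w_m(j)w_m(j+1)}$, which tends to $1$ as $m\to\infty$. So we can fix $m$ such that this density has second moment at most $p$. We then fix $\eps,\tau$ as in Proposition \ref{prop:closed}.

Let $u\neq v$ be cells with $|u-v|\le L/10$. The disc of radius $4|u-v|+C$ around $u$ embeds in $\bZ^2$, where we declare all other edges open. Proposition \ref{prop:phase} provides a phase estimator. The event $O$ has probability at least $1-8p\geq3/4$, so Lemma \ref{lm:red} yields
\[
\int_u\int_v\gamma\geq\frac{c\,\eps\kappa}{m^3g}\,(2+|u-v|)^{-\eta}.
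\]
Each of the two regions in the definition of $\bar\gamma$ contains at least two cells, and $\gamma\geq0$. The lower bound in \eqref{eq:main} follows.

For the upper bound, consider cells $u,v$ whose centers have distance $r\geq8$. For $0<t\le1$, let $\lambda(x)=t\log(|x-u|/2)$, truncated to the interval $[0,t\log(r/4)]$; here $|x-u|$ is the planar distance to the center of $u$. Let $W=\cN(\lambda)$ and $B=a^*(\one_u)a(\one_v)$. Then $e^WBe^{-W}=(r/4)^{-t}B$, and $\|B\|\le C\fa^{-d}$ because of the hard core. Moreover $\operatorname{Re}\,e^W\cK e^{-W}=\cK-\cN(|\nabla\lambda|^2)$. Lemma \ref{lm:schatten} with $s=\beta$ and Lemma \ref{lm:F}(a) give
\[
\int_u\int_v\gamma\le\frac{C}{\fa^{d}}\,r^{-t}\,Z^{-1}\big\|e^We^{-\beta\cK}e^{-W}\big\|_1\le\frac{C}{\fa^{d}}\,r^{-t+C\beta t^2/g}.
\]
We choose $t=cg/\beta$ with $c$ small. For $r<8$ we only use the bound on $\|B\|$. Summing over the cells that meet the two averaging regions, we obtain the upper bound in \eqref{eq:main}. \qed

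\section{A-priori bounds on the Gibbs state}\label{sec:apri}

In this section we prove Proposition \ref{prop:closed}. Throughout, $\fa$ is sufficiently small. For an open set $\Omega\subset\Lambda$ and a bounded real function $w$, let $Z_\Omega(w)$ be the trace of $e^{-\beta(\cK-\cN(w))}$ for particles confined to $\Omega$ by Dirichlet conditions. The function
\[
F(w)=\beta^{-1}\log\big(Z_\Lambda(w)/Z\big)
\]
is convex, increasing and translation invariant, and $F(0)=0$. For a set $A$ of $|A|$ cells, $A_t$ denotes the region obtained by replacing each of its unit squares by the concentric square of side $t$.

\begin{lemma}\label{lm:F}
\begin{itemize}
\item[(a)] If $0\le w\le1$, then $F(w)\le Cg^{-1}\sum_u\sup_uw$, where the sum runs over the cells.
\item[(b)] For every set of cells $A$, we have $F(-3000\,\one_{A_{3/4}})\le-c|A|/g$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha:\Lambda\to[0,\pi/2]$ be Lipschitz, $\Omega_1=\{\alpha>0\}$ and $\Omega_2=\{\alpha<\pi/2\}$. The map
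\[
\psi\mapsto\psi(X_1\cup X_2)\prod_{x\in X_1}\sin\alpha(x)\prod_{x\in X_2}\cos\alpha(x)
\]
is an isometry into the tensor product of the hard-core Fock spaces over $\Omega_1$ and $\Omega_2$. It increases the kinetic energy by $\cN(|\nabla\alpha|^2)$. By the min-max principle,
\begin{equation}\label{eq:IMS}
Z_\Lambda(w)\le Z_{\Omega_1}(w+|\nabla\alpha|^2)\;Z_{\Omega_2}(w+|\nabla\alpha|^2).
\end{equation}

(a) We first note that $n\geq C$ particles in one cell, with Neumann conditions, have energy at least $cgn^2$. To see this, divide the cell into congruent boxes $D$ of bounded aspect ratio, whose number is between $n/C$ and $n/2$. If $y\in D$ and $\phi$ vanishes within distance $\fa$ of $y$, the Poincar\'e inequality with capacity gives $\int_D|\nabla\phi|^2\geq cg|D|^{-1}\int_D|\phi|^2$. We apply this in each variable, with the others fixed, and we observe that at least $n/2$ particles share their box with another one. We use half of the kinetic energy in this way and compare the other half with the ideal gas at chemical potential $-1$. By Neumann bracketing, it follows that a union of $k$ cells, at any chemical potential below $3000$, has partition function at most $e^{C\beta k/g}$.

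Now take $\alpha=\frac\pi2\min\{1,\dist(\cdot,A)\}$, so that $|\nabla\alpha|^2\le3\,\one_{A_3}$. Then \eqref{eq:IMS} gives
\[
F(54\,\one_A)\le F(3\,\one_{A_3})+C|A|/g .
\]
The set $A_3$ is a union of nine translates of $A$. By convexity, $F(3\,\one_{A_3})\le\frac12F(54\,\one_A)$. Hence $F(\one_A)\le F(54\,\one_A)\le C|A|/g$. For general $w$, we use convexity once more, with $w\le\int_0^1\one_{A(t)}dt$ and $A(t)=\{u:\sup_uw>t\}$.

(b) Take $\alpha=\frac\pi2\min\{1,8\dist(\cdot,A_{1/2})\}$, so that $|\nabla\alpha|^2\le160\,\one_{A_{3/4}}$. On $\Omega_2$ the chemical potential in \eqref{eq:IMS} is below $-1$, and we compare with the ideal gas. This gives
\[
Z_\Lambda(-3000\,\one_{A_{3/4}})\le e^{C\beta|A|}Z_{\Omega_1}(0).
\]
On the other hand, $Z\geq Z_{\Omega_1}(0)\,e^{\beta|A|(\mu n-E_n)}$ for every $n$, where $E_n$ is the Dirichlet ground state energy of $n$ particles in one component of $A_{1/4}$.

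We bound $E_n$ as in Dyson \cite{Dy}, using that the bosonic ground state energy equals the one without symmetry. Let $\Psi_n$ be a normalized ground state and let $\varphi$ be the one-particle ground state, for which $\|\nabla\varphi\|_2^2=32\pi^2$. Let $f$ increase from $f(\fa)=0$ to $f(b)=1$, logarithmically with $b=\sqrt\fa$ if $d=2$, and linearly with $b=2\fa$ if $d=3$. Then $\int|\nabla f|^2+b^d\le Cg$. The trial function $\Psi_n(X)\varphi(x)f(\dist(x,X))$ shows that
\[
E_{n+1}-E_n\le\frac{64\pi^2+Cng}{1-Cng}\le1500\qquad\text{for }n\le c/g.
\]
Since $\mu\geq1600$, there is $n$ with $\mu n-E_n\geq c/g$, and (b) follows.
\end{proof}

The next lemma converts bounds on $F$ into bounds on Schatten norms.

\begin{lemma}\label{lm:schatten}
Let $0<s\le\beta$. Suppose that $V(0)=1$ and $V'(t)=-\cK_tV(t)$ for $0<t\le s$, where $\operatorname{Re}\cK_t\geq\cK-\cN(w)-b$ as quadratic forms. Then
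\[
\|V(s)\|_{\beta/s}\le e^{s(b+F(w))}Z^{s/\beta}.
\]
\end{lemma}

\begin{proof}
Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $\cK-\cN(w)-b$. Differentiating the norm of $V(t)\psi_1\wedge\dots\wedge V(t)\psi_k$, we see that the product of the $k$ largest singular values of $V(s)$ is at most $e^{-s(\lambda_1+\dots+\lambda_k)}$, for every $k$. This weak logarithmic majorization implies the corresponding inequality for all Schatten norms.
\end{proof}

Let $\cW$ be the Wiener measure on paths for which $\omega(0)$ is distributed according to Lebesgue measure on $\Lambda$. The $k$-point correlation function $\rho^{(k)}$ is defined by
\[
\bE\sum_{\text{distinct }j_1,\dots,j_k}\Phi(\omega_{j_1},\dots,\omega_{j_k})=\int\Phi\,\rho^{(k)}\,d\cW^{\otimes k}.
\]
Part (b) below plays the role of Ruelle's bound \cite{Ru}.

\begin{lemma}\label{lm:ruelle}
\begin{itemize}
\item[(a)] There is $c_0>0$ such that, at any fixed time and for any set of cells $A$, the probability that every cell in $A$ contains fewer than $c_0/g$ particles is at most $e^{-c_0|A|/g}$.
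\item[(b)] Let $z_1,\dots,z_k\in\Lambda$, with at most $J$ of them in any cell. If $\fa$ is small enough, depending on $J$, then
\[
\rho^{(k)}(\omega_1,\dots,\omega_k)\le\prod_{i=1}^k\frac Cg\,(1+|\omega_i^--z_i|)^3(1+|\omega_i^+-z_i|)^3,
\]
with $C$ independent of $\tau$, $k$ and $J$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $0\le\chi\le1$ be supported in $A$ and equal to $1$ on $A_{3/4}$, with $|\nabla\chi|\le8$. The family $V(t)=e^{-t\cN(\chi^2)/s}e^{-t\cK}$ satisfies the assumption of Lemma \ref{lm:schatten} with $b=0$ and $w=(256-1/s)\chi^2$. We fix $s=\min\{\beta_0,1/3256\}$. H\"older's inequality and Lemma \ref{lm:F}(b) give
\[
\bE\,e^{-\cN(\chi^2)}=Z^{-1}\tr\,V(s)e^{-(\beta-s)\cK}\le e^{sF(w)}\le e^{-2c_0|A|/g},
\]
and (a) follows from Markov's inequality.

(b) Let $s=\beta_0/4$ and $D^\pm=a_{\omega_1^\pm}\cdots a_{\omega_k^\pm}e^{-s\cK}$. Dropping, inside the window, all constraints that involve one of the $k$ given paths, we find
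\begin{equation}\label{eq:rhok}
\rho^{(k)}(\omega_1,\dots,\omega_k)\le C^kZ^{-1}\tr\,(D^+)^*e^{-2\tau\cK}D^-e^{-(\beta-2s-2\tau)\cK}.
\end{equation}
With the heat kernel $p_t$ of $\Lambda$, we define
\[
t_i^\pm=\sqrt g\,(1+|\omega_i^\pm-z_i|)^{-3},\qquad f^\pm(x)=\sum_{i=1}^kt_i^\pm\sup_{s/2\le t\le s}p_t(\omega_i^\pm,x).
\]
Consider the Feynman-Kac representation of $D^\pm$ on $[0,s]$. For given $s_1,\dots,s_k\in[0,s/2]$, drop the constraints on the trajectory ending at $\omega_i^\pm$ after time $s_i$. This bounds the kernel of $D^\pm$ by $C^k$ times that of $e^{-s\cK}$ with the operators $a(p_{s-s_i}(\omega_i^\pm,\cdot))$ inserted at the times $s_i$. We average over $s_1,\dots,s_k$ and compare with the Dyson series of $e^{-s(\cK-a(f^\pm))}$, all of whose terms have non-negative kernels. In the sense of kernels, we obtain
\begin{equation}\label{eq:dyson}
D^\pm\le C^k\prod_{i=1}^k(t_i^\pm)^{-1}\;e^{-s(\cK-a(f^\pm))}.
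\end{equation}
For $f=f^\pm$, we have $\sum_u\sup_uf\le Ck\sqrt g$ and $f(x)\le C\sqrt g\sum_i(1+|x-z_i|)^{-3}\le CJ\sqrt g\le1$. Moreover
\[
\operatorname{Re}a(f)\le\cN(\sqrt g\,f)+g^{-1/2}\int f .
\]
Lemmas \ref{lm:schatten} and \ref{lm:F}(a) imply that $\|e^{-s(\cK-a(f))}\|_{\beta/s}\le C^kZ^{s/\beta}$. We insert \eqref{eq:dyson} in \eqref{eq:rhok} and apply H\"older's inequality.
\end{proof}

We also need to bound the probability of collisions. Let $n(\omega)$ be the smallest number of time intervals that cover the window and on each of which $\omega$ has diameter at most $1$. The following lemma is proven in Appendix \ref{sec:app}.

\begin{lemma}\label{lm:hit}
Let $o$ be a detour with given admissible endpoints, through a given point. For every $b\geq1$ there is $C_b$, independent of $\tau$, such that for $\fa$ small enough, depending on $\tau$,
\[
\int b^{\,n(\omega)}\;\bP(o\text{ collides with }\omega)\;\cW(d\omega)\le C_b\,g\,\tau .
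\]
\end{lemma}

We call a set of edges \emph{separated} if their mutual distances exceed $100$. Let $A$ be separated. For $e\in A$, let $q_e(\omega)$ be the probability that $\omega$ collides with at least one of $J$ random detours for $e$. We claim that, for all $C_1$, $J$ and $0<\delta<1$, if first $\tau$ and then $\fa$ are chosen small enough,
\begin{equation}\label{eq:part}
\sum_{\mathcal P}\prod_{B\in\mathcal P}\frac{C_1}g\int n(\omega)^6\prod_{e\in B}q_e(\omega)\;\cW(d\omega)\le(2\delta)^{|A|},
\end{equation}
where the sum runs over the partitions $\mathcal P$ of $A$. Indeed, at most $n(\omega)$ of the numbers $q_e(\omega)$ are non-zero. We multiply each block by $\delta^{-|B|}$ and label it by its first edge. This bounds the left side of \eqref{eq:part} by
\[
\delta^{|A|}\prod_{e\in A}\Big(1+\frac{C_1}g\int n(\omega)^6\,(2/\delta)^{n(\omega)}\,q_e(\omega)\,\cW(d\omega)\Big),
\]
and \eqref{eq:part} follows from Lemma \ref{lm:hit}.

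\begin{proof}[Proof of Proposition \ref{prop:closed}]
For an edge $e$, let $N_e$ be the number of paths with $\omega^-\in u(e)$, and let $S_e$ index those among them that have diameter at most $1$. For $i\in S_e$, let $r_i$ be the probability that a detour with law $\sQ^e_{\omega_i^-,\omega_i^+}$ collides with one of the paths $\omega_j$, $j\neq i$. If $e$ is closed, one of the following events occurs.
\begin{itemize}
\item[(E1)] $N_e<c_0/g$.
\item[(E2)] $N_e-|S_e|>c_0/(4g)$.
\item[(E3)] $\sum_{i\in S_e}r_i>c_0/(4g)$.
\item[(E4)] $\sum_{i\in S_e}(1-r_i)\geq c_0/(2g)$, but $e$ is not active.
\item[(E5)] $e$ is active, and one of its detours collides with a detour of another mobile path through a different slot.
\item[(E6)] $e$ is active, and one of its detours collides with a non-mobile path.
\end{itemize}
Let $\delta>0$. We show that, if $\eps$, $\tau$ and $\fa$ are chosen small in this order, then for each of the six types and for every separated set $A$, the probability that this type occurs at all $e\in A$ is at most $\delta^{|A|}$. This is enough. Every set $A$ contains a separated set of $k\geq|A|/C$ edges, and all these edges are closed with probability at most $6^k\delta^{k/6}$.

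For (E1) we use Lemma \ref{lm:ruelle}(a). For (E2), Markov's inequality and Lemma \ref{lm:ruelle}(b) give, for each edge, the factor
\[
C\int_{\omega^-\in u(e),\;n(\omega)>1}n(\omega)^6\;\cW(d\omega),
\]
which tends to $0$ with $\tau$.

For (E3), we bound the probability by the expectation of $\prod_{e\in A}\frac{4g}{c_0}\sum_{i\in S_e}r_i$, and we bound $r_i$ by a sum over the possible collision partners. A partner may serve several edges, which defines a partition of $A$. It cannot belong to $S_{e'}$ for another $e'\in A$, because $A$ is separated. We apply Lemma \ref{lm:ruelle}(b), placing the point $z_j$ of each partner in one of the edges that it serves. The result is at most $C^{|A|}$ times the left side of \eqref{eq:part}.

For (E4), we claim that
\begin{equation}\label{eq:resample}
\bE\Big[\prod_{e\in A}\one(e\text{ is not active})\sum_{i\in S_e}\kappa\,(1-r_i)\Big]\le(n_*+1)^{|A|}.
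\end{equation}
Fix the exterior data and indices $i_e$, $e\in A$. The factor $\kappa(1-r_{i_e})$ is the mass, under $\kappa\sQ^e$, of the new paths that avoid all $\omega_j$ with $j\neq i_e$. By \eqref{eq:pi}, $\kappa\sQ^e$ is the law of a free bridge, restricted to the event that it gets the mark $e$. New paths for different $e\in A$ cannot collide. We drop all constraints on the old paths $\omega_{i_e}$ and integrate them out. What remains is at most the probability that, for all $e\in A$, the path $i_e$ has the mark $e$ and at most $n_*+1$ paths have this mark. Summing over the indices proves \eqref{eq:resample}. So (E4) costs a factor $2g(n_*+1)/(c_0\kappa)\le4\eps/c_0$ for each edge. This fixes $\eps$, independently of $\tau$.

For (E5) and (E6), we sum over the at most $C^{|A|}$ possibilities for the set $A'$ of active edges within distance $20$ of $A$. Given all paths, the probability that specified lists are the mobile paths of the edges $e'\in A'$ is at most the product, over the paths in these lists, of $2\pi_{e'}(\omega)/n_*$. We apply Lemma \ref{lm:ruelle}(b) to these paths and, in the case of (E6), to the collision partners as well. By \eqref{eq:pi}, each mobile path is then integrated against
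\[
\frac{C}{gn_*}\,\pi_{e'}(\omega)\,\cW(d\omega)=\frac C\eps\,\one\big((x,y)\text{ admissible for }e'\big)\,p_{2\tau}(x,y)\,dx\,dy\;\sQ^{e'}_{x,y}(d\omega).
\]
This measure has mass at most $C/\eps$. Hence, at the cost of a factor $(C/\eps)^{Cm|A|}$ which does not depend on $\tau$, we may assume that the mobile paths of $A'$ are independent detours. In this situation the neighbourhoods of different edges of $A$ are independent. As in the proof of Lemma \ref{lm:red}, two detours of different mobile paths through different slots are independent, and the law of each is bounded by $C_\tau\cW$. By Lemma \ref{lm:hit}, (E5) therefore costs a factor $C_{m,\tau}\,g$ for each edge, which tends to $0$ with $\fa$. For (E6) we are left with the sum \eqref{eq:part}, with $J=2mM$. We choose the parameter $\delta$ in \eqref{eq:part} small enough to compensate the factor $(C/\eps)^{Cm}$.
\end{proof}

\section{Estimation of the phase}\label{sec:phase}

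In this section we prove Proposition \ref{prop:phase}; the constants $c,C$ are now absolute. We choose first $\delta>0$ small, depending on $\eta$, then $R_0$ large, and finally $p\le1/R_0$ small.

The closed edges need not be independent. To deal with this, we define for $Y\geq0$
\[
\bE^*Y=\sup_\nu\int\bE_\zeta Y\;\nu(d\cC),
\]
where the supremum runs over all measures $\nu$ with $\nu(A\subset\cC)\le p^{|A|}$ for every finite $A$, including $A=\emptyset$. We write $\bP^*(E)=\bE^*\one_E$. The functional $\bE^*$ dominates the true expectation, it is subadditive, and it satisfies H\"older's inequality. If $Y_1,Y_2\geq0$ depend on disjoint finite sets of edges $E_1,E_2$, then
\begin{equation}\label{eq:indep}
\bE^*(Y_1Y_2)\le\bE^*Y_1\;\bE^*Y_2 .
\end{equation}
In fact, for $A\subset E_1$, the marginal of $p^{-|A|}\one(A\subset\cC)\,\nu$ on $E_2$ is again one of the allowed measures. Hence so is the marginal of $(\bE_\zeta Y_2/\bE^*Y_2)\,\nu$ on $E_1$, and this is \eqref{eq:indep}.

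\subsection{Removing the vortices}

We identify the faces of $\bZ^2$ with their centers. Let $\sigma(z)$ be the circulation of $\zeta$ around the face $z$, a real number with $|\sigma(z)|\le2$. Only $\sigma$ modulo $1$ is invariant under $\zeta\to\zeta+\nabla\vartheta$. We construct invariant approximations $\hat\sigma^k$ of $\sigma$. We use the scales
\[
K_k=R_k^{1/10},\qquad Q_k=K_k^{1/4},\qquad r_k=K_k^2R_k,\qquad R_{k+1}=100\,r_k,\qquad Q_{-1}=1 .
\]
Let $\varphi_z^k(w)$ be the function $\log(r_k/|w-z|)/\log K_k$, truncated to $[0,1]$. It equals $1$ for $|w-z|\le K_kR_k$ and vanishes for $|w-z|\geq r_k$. Let $[t]$ be the integer nearest to $t$, with ties broken towards $0$. We set $\hat\sigma^0=\sigma-[\sigma]$ and, recursively,
\[
I^k_z=\big[\langle\varphi_z^k,\hat\sigma^k\rangle\big],\qquad\hat\sigma^{k+1}=\hat\sigma^k-t^k .
\]
Here $t^k(z)=I_z^k$ if $|I_z^k|\le Q_k$ and if $(|I_z^k|,z)$ is lexicographically the largest of the pairs $(|I_w^k|,w)$ with $|w-z|\le3r_k$. Otherwise $t^k(z)=0$.

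To analyze this procedure, we split the integer-valued error $\hat\sigma^k-\sigma$ into neutral molecules and free charges $s^k$. We start from $s^0=-[\sigma]$. Given $s^k$, we join two points in the support of $s^k-t^k$ if their distance is at most $2r_k$. The restriction $q$ of $s^k-t^k$ to a connected component is a \emph{molecule of level $k$} if it has diameter at most $2r_k$, total charge $0$ and $\|q\|_1\le2Q_k$. Let $b^k$ be the sum of these molecules, and let $s^{k+1}=s^k-t^k-b^k$. Then
\begin{equation}\label{eq:split}
\hat\sigma^k=\sigma+\sum_{l<k}b^l+s^k .
\end{equation}
By induction, $\hat\sigma^k(z)$, $s^k(z)$ and the molecule of level $k-1$ containing $z$ depend only on $\zeta$ in the disc $B(z,R_k)$. They change sign under $\zeta\to-\zeta$. We denote the noise in the test $I_z^k$ by
\[
N_z^k=\Big\langle\varphi_z^k,\;\sigma+\sum_{l<k}b^l\Big\rangle,
\]
and we let $Y_z^k$ be the $\ell^1$-norm of $s^k$ on $B(z,R_{k+1})$.

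\begin{lemma}\label{lm:ind}
For all $k\geq0$ and all $z$,
\begin{equation}\label{eq:ind}
\bP^*\big(s^k(z)\neq0\big)\le R_k^{-20},\qquad\bE^*e^{Y_z^k/Q_{k-1}}\le2,\qquad\bP^*\big(|N_z^k|\geq1/8\big)\le R_k^{-30}.
\end{equation}
\end{lemma}

The proof uses a concentration bound, which we will need again in Section \ref{sub:est}.

\begin{lemma}\label{lm:conc}
Assume \eqref{eq:ind} at all levels $l<k$. Let
\[
G(z)=\frac{b\,\one(|z-z_0|\le\ell')}{\ell+|z-z_0|},\qquad\text{with }0<b\le C\text{ and }\ell'\geq\ell\geq K_kR_k .
\]
Let $X=\sum_ef_e\zeta_e+\sum_qx(q)$, where $q$ runs over the molecules of levels $l<k$. Assume that $f$ and $x$ are deterministic, that $x(-q)=-x(q)$, that $|f_e|\le G(e)$, and that $|x(q)|\le Q_lR_{l+1}G(z)$ for some $z$ in the support of $q$. Then, for all $\cC$ outside an event with $\bP^*\le\exp(-\delta K_k\|G\|_2^2/2)$,
\begin{equation}\label{eq:mgf}
\bE_\zeta\,e^{\lambda X}\le\exp\big(C\delta\lambda^2\|G\|_2^2\big)\qquad\text{for }|\lambda|\le K_k^{1/2}.
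\end{equation}
\end{lemma}

\begin{proof}
Tile the plane with squares $D$ of side $R_{l+1}$. Let $X_{l,D}$ be the contribution of the molecules of level $l$ whose lexicographically first point lies in $D$. There are at most $C$ of them, so
\[
|X_{l,D}|\le CQ_lR_{l+1}G_D\le CK_k^{-3/4},
\]
where $G_D$ is the supremum of $G$ within distance $R_{l+1}$ of $D$. A molecule can meet $D$ only if $s^l(z)\neq0$ or $|N_z^l|\geq1/8$ for some $z$ within distance $R_{l+1}$ of $D$. By \eqref{eq:ind},
\begin{equation}\label{eq:mol}
\bP^*(\text{a molecule of level }l\text{ meets }D)\le CR_{l+1}^2R_l^{-20}\le R_l^{-17}.
\end{equation}
We regard the terms $f_e\zeta_e$ as variables $X_{l,D}$ with $l=-1$, and note that $\bE^*\zeta_e^2\le2p$. Let $V_{l,D}=2^l\,\bE_\zeta X_{l,D}^2$ and $V=\sum_{l,D}V_{l,D}$. Since $\sum_DR_{l+1}^2G_D^2\le C\|G\|_2^2$, we find
\[
\sum_{l,D}\bE^*V_{l,D}\le CR_0^{-1}\|G\|_2^2 .
\]
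At each level, the variables fall into boundedly many classes within which they depend on disjoint sets of edges. We separate levels and classes by H\"older's inequality, with exponents $C2^l\le K_k^{1/8}$. Each $X_{l,D}$ is odd in $\zeta$, hence centered for every $\cC$. With $e^t\le1+t+t^2$ for $|t|\le1$, we obtain $\bE_\zeta e^{\lambda X}\le e^{C\lambda^2V}$ for $|\lambda|\le K_k^{1/2}$. The same decomposition, with \eqref{eq:indep} and $e^t\le1+2t$ for $0\le t\le1$, gives
\[
\bE^*e^{K_kV}\le\exp\big(CR_0^{-1}K_k\|G\|_2^2\big).
\]
By Markov's inequality, $V\le\delta\|G\|_2^2$ outside an event of the stated size.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:ind}]
For $k=0$, the first two bounds hold if $p$ is small, because $|s^0|\le2$ and $\bP^*(s^0(z)\neq0)\le Cp$.

The third bound at level $k$ follows from \eqref{eq:ind} at the lower levels. After a summation by parts, Lemma \ref{lm:conc} applies to $X=N_z^k$, with $b=C/\log K_k$, $\ell=K_kR_k$ and $\ell'=2r_k$. Here $\|G\|_2^2\asymp1/\log K_k$. We take $\lambda=\pm5000\log K_k$ in \eqref{eq:mgf}. For small $\delta$, we get
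\[
\bP^*\big(|N_z^k|\geq1/8\big)\le2K_k^{-600}+e^{-c\delta K_k/\log K_k}\le R_k^{-30}.
\]

Now assume \eqref{eq:ind} at level $k$. We claim that $s^{k+1}(z)=0$ under the following three conditions:
\begin{itemize}
\item[(i)] the part of the support of $s^k$ in $B(z,R_{k+1})$ has diameter at most $3R_k$;
\item[(ii)] $Y_z^k\le Q_k$;
\item[(iii)] $|N_w^k|<1/8$ for all $w\in B(z,R_{k+1})$.
\end{itemize}
This is clear if the set in (i) is empty. Otherwise, let $w_0$ be one of its points and let $n$ be its total charge. The function $\varphi_w^k$ has Lipschitz constant at most $1/(K_kR_k)$. By \eqref{eq:split},
\[
\big|\langle\varphi_w^k,\hat\sigma^k\rangle-n\,\varphi_w^k(w_0)\big|<1/4\qquad\text{for }w\in B(z,99\,r_k).
\]
So $I_w^k$ lies between $0$ and $n$, it vanishes for $|w-w_0|\geq r_k$, and it equals $n$ at $w=w_0$. If $|w_0-z|>2r_k$, then $s^k(z)=t^k(z)=0$. If $|w_0-z|\le2r_k$, then on $B(z,90\,r_k)$ we have $t^k=n\delta_w$, for a single $w$ with $|w-w_0|\le r_k$. On this disc, $s^k-t^k$ is then zero or a single molecule. The claim follows.

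We bound the probability that (i) fails with \eqref{eq:indep}. Since $R_{k+1}=100R_k^{6/5}$, we obtain
\[
\bP^*\big(s^{k+1}(z)\neq0\big)\le CR_{k+1}^4R_k^{-40}+2e^{-Q_k/Q_{k-1}}+CR_{k+1}^2R_k^{-30}\le R_{k+1}^{-20}.
\]

Finally, cover $B(z,R_{k+2})$ with at most $R_{k+1}$ squares $D$ of side $R_{k+1}$, with centers $z_D$. Let $Y_D$ be the $\ell^1$-norm of $s^{k+1}$ on $D$. The points in the support of $t^k$ have mutual distances larger than $3r_k$, so $Y_D\le Y^k_{z_D}+CQ_k$. The squares fall into a bounded number $C_2$ of classes within which the $Y_D$ depend on disjoint sets of edges. We have $Q_k\geq2C_2Q_{k-1}$, and Cauchy-Schwarz gives
\[
\bE^*e^{C_2Y_D/Q_k}\le1+C\,\bP^*(Y_D\neq0)^{1/2}\le1+CR_{k+1}^{-9}.
\]
With H\"older's inequality and \eqref{eq:indep}, we conclude that $\bE^*e^{Y_z^{k+1}/Q_k}\le2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:phase}}\label{sub:est}

Let $r=|u-v|$ and $\ell(z)=\dist(z,\{u,v\})$. Let $j$ be the unit flow along a shortest lattice path from $u$ to $v$. Consider the branch of $\pm\frac1{2\pi}\arg\frac{z-u}{z-v}$ that is cut along this path and vanishes at infinity. We multiply it by a cutoff that equals $1$ on $B(u,2r)$, vanishes outside $B(u,3r)$ and has gradient at most $C/r$, and we call the result $\psi$. With the appropriate choice of sign, the jump of $\psi$ cancels $j$ in a summation by parts. Hence
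\begin{equation}\label{eq:flow}
\langle j,\zeta\rangle+\langle\psi,\sigma\rangle=\sum_ef_e\zeta_e,\qquad|f_e|\le\frac{C}{1+\ell(e)}\,.
\end{equation}

We apply the correction of level $k$ only on $\Omega_k=\{\ell\geq R_{k+2}\}$. That is, we define
\[
\hat\sigma=\hat\sigma^0-\sum_{k\geq0}\one_{\Omega_k}t^k,\qquad U=\exp2\pi i\big(\langle j,\zeta\rangle+\langle\psi,\hat\sigma\rangle\big).
\]
Since $\hat\sigma$ is invariant, $U$ is a phase estimator. It depends only on the edges in $B(u,4r+C)$. Let $\Omega_{-1}$ be the whole plane. From $t^k=s^k-b^k-s^{k+1}$ we find
\begin{equation}\label{eq:final}
\hat\sigma-\sigma=\sum_{k\geq0}\one_{\Omega_k}b^k+\sum_{k\geq0}\one_{\Omega_{k-1}\setminus\Omega_k}s^k .
\end{equation}

A molecule $q$ of level $k$ that is contained in $\Omega_k$ lies in a disc on which $\psi$ differs by integers from a function with gradient at most $C/\ell$. Since $q$ is neutral and integer-valued, $\langle\psi,q\rangle$ equals, modulo $1$, a number $x(q)$ which is odd in $q$ and satisfies $|x(q)|\le CQ_kR_{k+1}/\ell(z)$ for $z$ in its support. The other terms in \eqref{eq:final} come from molecules cut by the boundary of $\Omega_k$ and from free charges $s^k$ outside $\Omega_k$. We call them \emph{exceptional}. By \eqref{eq:ind} and \eqref{eq:mol},
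\begin{equation}\label{eq:exc}
\bP^*(\text{there is an exceptional term})\le\sum_{k\geq0}CR_{k+2}^2R_k^{-17}\le R_0^{-10}.
\end{equation}

We divide $B(u,4r+C)$ into the shells
\[
S_i=\Big\{z:\ 2^i\le\frac{1+|z-u|}{1+|z-v|}<2^{i+1}\Big\}.
\]
At most $C\log(2+r)$ of them are non-empty. On $S_i$ we have $1+\ell\asymp\ell_i:=2^{-|i|}r$, and $S_i$ has diameter at most $C\ell_i$. Let $X_i$ be the sum of the terms $f_e\zeta_e$ with $e\in S_i$ and of the terms $x(q)$ for which the first point of $q$ lies in $S_i$. Let $X_i'$ be the contribution to $\langle\psi,\hat\sigma\rangle$ of the exceptional charges in $S_i$. By \eqref{eq:flow} and \eqref{eq:final},
\[
U=\prod_iU_i,\qquad U_i=e^{2\pi i(X_i+X_i')}.
\]

We claim that, with probability at least $3/4$, the set $\cC$ is such that
\begin{equation}\label{eq:Ui}
\bE_\zeta|U_i-1|^2\le C\delta\qquad\text{for all }i.
\end{equation}
If $\sup_{S_i}\ell\geq R_1$, let $k$ be the largest index with $R_{k+1}\le\sup_{S_i}\ell$. Only molecules of levels $l<k$ contribute to $X_i$. Moreover $\ell_i\geq K_kR_k$ and $K_k\geq\max\{K_0,c\,\ell_i^{1/20}\}$. Lemma \ref{lm:conc} applies with $\|G\|_2\asymp1$. It gives $\bE_\zeta X_i^2\le C\delta$, except with probability $e^{-c\delta K_k}$. The sum of these probabilities over $i$ is small for large $R_0$. There are at most $C\log R_1$ other shells. No molecules contribute to them, so that $\bE^*X_i^2\le Cp$. We apply Markov's inequality to these bounds and to \eqref{eq:exc}, and \eqref{eq:Ui} follows.

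Fix such a set $\cC$. The factor $U_i$ depends only on the edges within distance $C+C\ell_i/K_0$ of $S_i$. We group the factors into consecutive blocks of a large, fixed length. This gives
\[
U=\prod_{i=1}^n(1+y_i),\qquad n\le C\log(2+r),\qquad\bE_\zeta|y_i|^2\le\delta_1^2:=C\delta,
\]
where $y_i$ and $y_{i'}$ depend on disjoint sets of edges if $|i-i'|\geq2$. Let $P_k=\bE_\zeta\prod_{i\le k}(1+y_i)$, with $P_0=P_{-1}=1$. We expand the product and sort the terms according to the run of factors $y_i$ that ends at $i=k$. We obtain
\[
P_k=P_{k-1}+\sum_{l=1}^k\bE_\zeta\big[y_ky_{k-1}\cdots y_{k-l+1}\big]\,P_{k-l-1}.
\]
By Cauchy-Schwarz between the even and the odd indices, the expectation in the sum is at most $\delta_1^l$ in absolute value. By induction,
\[
|P_k/P_{k-1}-1|\le\sum_{l\geq1}(2\delta_1)^l\le4\delta_1 .
\]
Therefore $|\bE_\zeta U|\geq(1-4\delta_1)^n\geq(2+r)^{-\eta}$, if $\delta$ is small enough. \qed

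\appendix

\section{Proof of Lemma \ref{lm:hit}}\label{sec:app}

Under $\cW$ we have $\omega=x+B$, where $x$ is distributed according to Lebesgue measure and $B$ is a two-sided Brownian motion with $B(0)=0$. So the integral in the lemma equals $\bE\,b^{n(B)}|S|$, where $S$ is the $\fa$-neighbourhood of the range of $o-B$.

If $n(B)>k$, then $B$ makes $k$ successive exits from balls of radius $1/2$ in a time less than $1$. The exit times are independent copies of a positive random variable $t_1$. So this event has probability at most $e^\lambda(\bE e^{-\lambda t_1})^k$, for every $\lambda>0$. Hence $\bE\,b^{2n(B)}\le C_b$, and it is enough to show that $\bE|S|^2\le C(g\tau)^2$.

We may lift $o-B$ to $\mathbb R^d$, since this can only increase $|S|$. We divide the window into four intervals of length $\tau/2$, and on each of them we run the time starting from the end at which $o$ is pinned. On the first half of its time interval, a Brownian bridge from $0$ to $0$ has density at most $2^{d/2}$ with respect to Brownian motion. The conditioning to stay in the unit ball costs a bounded factor. We can therefore replace $o-B$ by a process $(Y_t)_{0\le t\le\tau}$ which is a multiple of Brownian motion, started at $0$, with a constant drift of size at most $C/\tau$. Let $S_\fa$ be the $\fa$-neighbourhood of its range.

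We apply the strong Markov property at the first time at which $Y$ comes within distance $\fa$ of a point $x$, and we integrate over $x$. This gives
\[
\bE|S_\fa|\int_0^{\tau^2}\bP(|Y_t|\le\fa)\,dt\le\int dx\int_0^{\tau+\tau^2}\bP(|Y_t-x|\le2\fa)\,dt\le C\tau\fa^d .
\]
For $\fa^2\le t\le\tau^2$ we have $\bP(|Y_t|\le\fa)\geq c\,\fa^dt^{-d/2}$. The time integral on the left is thus at least $c\,\fa^d/g$ for small $\fa$, and $\bE|S_\fa|\le Cg\tau$. Another application of the strong Markov property gives $\bE|S_\fa|^2\le2\,\bE|S_\fa|\,\bE|S_{2\fa}|\le C(g\tau)^2$. \qed

\begin{thebibliography}{99}
\small

\bibitem{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly, N. Srivastava. Group synchronization on grids. \emph{Math. Stat. Learn.} 1 (2018).

\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled, J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

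\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein. The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound. arXiv:2603.13084.

\bibitem{Be} V. L. Berezinskii. Destruction of long-range order in one-dimensional and two-dimensional systems possessing a continuous symmetry group. II. Quantum systems. \emph{Sov. Phys. JETP} 34 (1972).

\bibitem{BR} D. J. Bishop, J. D. Reppy. Study of the superfluid transition in two-dimensional $^4$He films. \emph{Phys. Rev. Lett.} 40 (1978).

\bibitem{BH} S. Bravyi, J. Haah. Quantum self-correction in the 3D cubic code model. \emph{Phys. Rev. Lett.} 111 (2013).

\bibitem{DG} P. Dario, C. Garban. Phase transitions for the XY model in non-uniformly elliptic and Poisson-Voronoi environments. arXiv:2311.16546.

\bibitem{DMS} A. Deuchert, S. Mayer, R. Seiringer. The free energy of the two-dimensional dilute Bose gas. I. Lower bound. \emph{Forum Math. Sigma} 8 (2020).

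\bibitem{Dy} F. J. Dyson. Ground-state energy of a hard-sphere gas. \emph{Phys. Rev.} 106 (1957).

\bibitem{EL} D. van Engelenburg, M. Lis. An elementary proof of phase transition in the planar XY model. \emph{Commun. Math. Phys.} 399 (2023).

\bibitem{FH} D. S. Fisher, P. C. Hohenberg. Dilute Bose gas in two dimensions. \emph{Phys. Rev. B} 37 (1988).

\bibitem{FGJMO} S. Fournais, T. Girardot, L. Junge, L. Morin, M. Olivieri. The ground state energy of a two-dimensional Bose gas. \emph{Commun. Math. Phys.} 405 (2024).

\bibitem{FS} S. Fournais, J. P. Solovej. The energy of dilute Bose gases II: the general case. \emph{Invent. Math.} 232 (2023).

\bibitem{FrS} J. Fr\"ohlich, T. Spencer. The Kosterlitz-Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Commun. Math. Phys.} 81 (1981).

\bibitem{Ga} P. G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103 (2001).

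\bibitem{GSe} C. Garban, A. Sep\'ulveda. Statistical reconstruction of the Gaussian free field and KT transition. arXiv:2002.12284.

\bibitem{GSp} C. Garban, T. Spencer. Continuous symmetry breaking along the Nishimori line. \emph{J. Math. Phys.} 63 (2022).

\bibitem{Gi} J. Ginibre. Some applications of functional integration in statistical mechanics. In \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches 1970), Gordon and Breach, 1971.

\bibitem{HJ} F. Haberberger, L. Junge. A second order upper bound to the free energy of the two dimensional Bose gas. arXiv:2604.10270.

\bibitem{HKCBD} Z. Hadzibabic, P. Kr\"uger, M. Cheneau, B. Battelier, J. Dalibard. Berezinskii-Kosterlitz-Thouless crossover in a trapped atomic gas. \emph{Nature} 441 (2006).

\bibitem{Ho} P. C. Hohenberg. Existence of long-range order in one and two dimensions. \emph{Phys. Rev.} 158 (1967).

\bibitem{KoT} T. Koma, H. Tasaki. Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models. \emph{Phys. Rev. Lett.} 68 (1992).

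\bibitem{KT} J. M. Kosterlitz, D. J. Thouless. Ordering, metastability and phase transitions in two-dimensional systems. \emph{J. Phys. C} 6 (1973).

\bibitem{LY} E. H. Lieb, J. Yngvason. The ground state energy of a dilute two-dimensional Bose gas. \emph{J. Stat. Phys.} 103 (2001).

\bibitem{MS} S. Mayer, R. Seiringer. The free energy of the two-dimensional dilute Bose gas. II. Upper bound. \emph{J. Math. Phys.} 61 (2020).

\bibitem{MBS} O. A. McBryan, T. Spencer. On the decay of correlations in $SO(n)$-symmetric ferromagnets. \emph{Commun. Math. Phys.} 53 (1977).

\bibitem{OA1} OpenAI. Ground-state condensation in the dilute hard-sphere gas. Preprint, September 24, 2026, github.com/openai/math.

\bibitem{OA2} OpenAI. Bose-Einstein condensation at positive temperature in the dilute hard-sphere gas. Preprint, October 5, 2026, github.com/openai/math.

\bibitem{PO} O. Penrose, L. Onsager. Bose-Einstein condensation and liquid helium. \emph{Phys. Rev.} 104 (1956).

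\bibitem{Ru} D. Ruelle. Superstable interactions in classical statistical mechanics. \emph{Commun. Math. Phys.} 18 (1970).

\bibitem{SU} R. Seiringer, D. Ueltschi. Rigorous upper bound on the critical temperature of dilute Bose gases. \emph{Phys. Rev. B} 80 (2009).

\end{thebibliography}

\end{document}
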